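\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\widetilde X}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}

\title[Pluricanonical maps of threefolds]{Pluricanonical maps of threefolds of general type in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that there is an absolute constant $m_0$ such that, for $m\ge m_0$, the $m$-canonical map of every minimal threefold of general type in positive characteristic is birational. In characteristic $p\ge5$ this covers all smooth projective threefolds of general type.
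\end{abstract}
\maketitle

\section{Introduction}\label{intro}

If $X$ is a smooth projective variety of general type, the linear system $|mK_X|$ defines a birational map for all large $m$. In characteristic $0$, Hacon--McKernan \cite{HM06}, Takayama \cite{Ta06} and Tsuji \cite{Ts07} proved that one value of $m$ serves all $X$ of a given dimension. Their proofs use vanishing theorems, subadjunction, and the fact that a subvariety through a very general point of $X$ is again of general type. None of these is available in positive characteristic.

\medskip

In characteristic $p>0$ the statement is known for surfaces, by Ekedahl \cite{Ek88} and Shepherd-Barron \cite{SB91}. Varieties of maximal Albanese dimension are studied in \cite{Zh14}. For a minimal terminal threefold of general type, L.~Zhang \cite{Zh20} proved that $|mK_X|$ is birational for $m\ge43$, provided $X$ is irregular or Gorenstein. For regular threefolds of unbounded Cartier index, he records the expectation that there is a bound depending only on the volume.

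\medskip

By a \emph{minimal threefold of general type} we mean a normal projective threefold $X$ over an algebraically closed field, with canonical singularities, such that $K_X$ is nef and big. Our main theorem is the following.

\begin{theorem}\label{Main}
There is an integer $m_0$ such that, for every prime $p$, every minimal threefold of general type $X$ in characteristic $p$ and every $m\ge m_0$, the map defined by $|mK_X|$ is birational onto its image.
\end{theorem}

For $p\ge5$, a smooth projective threefold of general type has a minimal model (\cite{HX15}, \cite{CTX15}, \cite{Bi16}, \cite{HW22}), with the same pluricanonical sections. So for $p\ge5$ the conclusion holds for \emph{all} smooth projective threefolds of general type. The constant depends neither on $p$ nor on the Cartier index.

\medskip

The treatment of regular threefolds in \cite{Zh20} goes through Riemann--Roch, which is where the singularities intervene. We use no information on the singularities beyond the sign of the discrepancies. We first prove the bound expected in \cite{Zh20}, in an explicit form.

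\begin{theorem}\label{Volume}
Let $X$ be a minimal threefold of general type in characteristic $p>0$. Then $|mK_X|$ is birational for every
$$m\ \ge\ 50+4\cdot10^7\,(K_X^3)^{-1/3}.$$
\end{theorem}

We show that if the Seshadri constant of $K_X$ at a generic point is much smaller than $(K_X^3)^{1/3}$, then $X$ has a rational fibration, together with pluricanonical sections vanishing to high order along a fiber (Theorem~\ref{thm:fibration}). The reduced fiber may be a rational curve or a non-normal surface. We prove a subadjunction inequality on the scheme-theoretic fiber, which nevertheless bounds the Seshadri constant from below (Theorem~\ref{thm:fiber}).

Theorem~\ref{Main} then follows from the next statement, which we derive from Theorem~\ref{Volume}.

\begin{theorem}\label{Lower}
There is a constant $v_0>0$ such that $K_X^3\ge v_0$ for all minimal threefolds of general type $X$, in all positive characteristics.
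\end{theorem}

Several questions remain. The proof of Theorem~\ref{Lower} is not effective, so we give no value for $m_0$. For $p=2,3$, we reach a smooth threefold only if it has a minimal model. In higher dimension we would need resolution of singularities, as well as a bound for generic fibers over imperfect fields.

\section{Preliminaries on minimal threefolds and Seshadri constants}\label{sec:notation}

In this section we set up the notation used in Sections~\ref{sec:trace} and~\ref{sec:two}.

\subsection{Minimal threefolds}\label{ss:minimal}
Let $X$ be a minimal threefold of general type over an algebraically closed field $k$ of characteristic $p>0$. Projective threefolds over $k$ have projective resolutions (\cite{CP09}). For a resolution $\pi:\tX\to X$ we write
$$K:=K_{\tX}=P+\Delta,\qquad P:=\pi^*K_X .$$
Thus $P$ is a nef and big $\Q$-divisor, and $\Delta$ is effective and $\pi$-exceptional. We fix $N>0$ such that $NK_X$ is Cartier, and denote by $\zeta$ the canonical section of $\sO(N\Delta)$. If $N\mid l$, then
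\begin{equation}\label{eq:divisible}
H^0(\tX,lK)=\zeta^{l/N}\cdot H^0(\tX,lP).
\end{equation}

Let $k_0\subset k$ be a countable algebraically closed field of definition for these data. Our statements are not affected by enlarging $k$, so we assume that $k$ is uncountable. If $V$ is a $k$-variety defined over a countable algebraically closed subfield $k_1$, we call $x\in V(k)$ \emph{generic over $k_1$} if it lies on no proper closed subset defined over $k_1$. A \emph{generic closed point} of $\tX$ is one which is generic over $k_0$. Any two of them are conjugate under $\operatorname{Aut}(k/k_0)$.

As $P$ is big, there is a multiple $l_0$ of $N$ with
\begin{equation}\label{eq:kodaira}
l_0P\sim H+G,
\end{equation}
where $H$ is very ample, $G$ is effective, and both are defined over $k_0$. As $K$ is big, for each $a>0$ and each residue class modulo $N$ there are an integer $j>0$ in that class and a section
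\begin{equation}\label{eq:gamma}
0\ne\gamma\in H^0(\tX,jK-aH)
\end{equation}
defined over $k_0$. For given $a$ we always take $(j,\gamma)$ from a fixed list of $N$ such pairs.

\subsection{Seshadri constants}
For a nef $\Q$-Cartier divisor $L$ on a projective scheme $V$ and a closed point $z$, put
$$\eps(L,z)=\inf_C\frac{L\cdot C}{\mult_zC},$$
where $C$ runs over the integral curves of $V$ through $z$. We write
$$\eps:=\eps(P,x),\qquad x\in\tX\ \text{a generic closed point}.$$
This number depends neither on $x$ nor on the resolution. It is positive by \eqref{eq:kodaira}.

We use Fujita's vanishing theorem (\cite{Fu83}): for a coherent sheaf $\mathcal F$ and an ample divisor $A$ on a projective scheme, there is $a_0$ such that $H^i(\mathcal F(aA+L))=0$ for all $i>0$, all $a\ge a_0$ and all nef Cartier divisors $L$. The following consequence is standard.

\begin{lemma}\label{lem:jets}
Let $V\subset\tX$ be a closed subscheme, $\Sigma\subset V$ a finite set of closed points, and $\rho>0$. Assume that $P\cdot C\ge\rho\sum_{z\in\Sigma}\mult_zC$ for all integral curves $C\subset V$. Then, for all sufficiently large $a$, the restriction map
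$$H^0(\tX,lP+aH)\to\bigoplus_{z\in\Sigma}\sO_{V,z}/\m_z^{\lfloor\rho l\rfloor}$$
is surjective for all $l\ge0$ divisible by $N$.
\end{lemma}

\begin{proof}
Let $\mu:V'\to V$ be the blow-up of the ideal $I$ of $\Sigma$, with exceptional divisor $D$. Then $l\mu^*P-\lfloor\rho l\rfloor D$ is nef, and $a_1\mu^*H-D$ is ample for some $a_1$. For a fixed large $a_2$ and all $a\ge a_1a_2$, Fujita vanishing gives $H^1(V',\mu^*(lP+aH)-iD)=0$, where $i=\lfloor\rho l\rfloor+a_2$. For $a_2$ large we also have $\mu_*\sO(-iD)=I^i$, so $H^1(V,I^i(lP+aH))=0$. Finally, for $a$ large, all sections of $lP+aH$ on $V$ lift to $\tX$, by Fujita vanishing for the ideal of $V$.
\end{proof}

\section{Preliminaries on the trace of Frobenius}\label{sec:trace}

In this section we produce pluricanonical sections whose degree is controlled by $\eps$ and not by $N$.

\medskip

The letter $q$ always denotes a power of $p$, and $I^{[q]}$ is the ideal generated by the $q$-th powers of the elements of $I$. Let $Z$ be a smooth threefold over $k$ and $L$ a divisor on $Z$. The iterated Cartier operator is an additive map of sheaves
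$$T:\sO(K_Z+qL)\to\sO(K_Z+L),\qquad T(h^qg)=h\,T(g).$$
Let $R$ be the local ring of a closed point, and trivialize the line bundles. Then $R$ is free of finite rank over $R^q$, and every $q^{-1}$-linear map $R\to R$ is of the form $T(h\,\cdot)$. Hence, for $g\in R$ and any ideal $I$,
\begin{equation}\label{eq:T1}
T(gR)\subset I\iff g\in I^{[q]}.
\end{equation}
In particular $T$ is surjective. A monomial in three local coordinates with exponents $\alpha_i$ lies in $(\m^n)^{[q]}$ for $n=\sum\lfloor\alpha_i/q\rfloor$. So for $g\neq0$,
\begin{equation}\label{eq:T2}
\ord T(g)>\frac{\ord g}{q}-3 .
\end{equation}
Note also that $\m^{3q}\subset\m^{[q]}\subset\m^q$. On $\tX$, with $L=(m-1)K$, we get
$$T:H^0\big(\tX,(q(m-1)+1)K\big)\to H^0(\tX,mK).$$

The next lemma is the criterion of Musta\c t\u a and Schwede \cite{MS14}, adapted to our situation.

\begin{lemma}\label{lem:birational}
If $m>1+6/\eps$, then $|mK|$ is birational.
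\end{lemma}

\begin{proof}
Let $x,y$ be generic closed points, possibly equal, and let $I=\m_x\m_y$. Then $I^{[q]}\supset\m_x^{3q}\m_y^{3q}$. Apply Lemma~\ref{lem:jets} to $V=\tX$ and $\Sigma=\{x,y\}$, with $\rho=\eps/|\Sigma|$. Multiply the sections obtained by a power of $\zeta$ and by a section $\gamma$ from \eqref{eq:gamma}; neither vanishes at $x$ or $y$. As $(m-1)\eps>6$, we find that $H^0((q(m-1)+1)K)$ surjects onto $\sO/I^{[q]}$ for $q$ large. Applying $T$, we see that $H^0(mK)$ surjects onto $\sO/I$.

The case $x=y$ shows that the map defined by $|mK|$ is generically finite and separable. Its fiber through a generic closed point consists of generic closed points, so the case $x\ne y$ shows that its degree is $1$.
\end{proof}

The following proposition takes the place of the differentiation lemma of \cite{EKL95}, which needs characteristic $0$. It is a global form of the extraction of Frobenius roots in \cite{BMS08}.

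\begin{proposition}\label{prop:root}
Let $x,y$ be generic closed points of $\tX$, let $0\ne s\in H^0(lK)$ with $l\ge1$, and let $u>0$ satisfy $u\ord_ys<l$. Put $m=\lfloor u+3/\eps\rfloor+2$. Then there is $\sigma\in H^0(mK)$ with
$$\sigma(y)\ne0,\qquad \ord_x\sigma>\frac ul\,\ord_xs-3 .$$
\end{proposition}

\begin{proof}
Let $g=s^{\lceil uq/l\rceil}$. For $q$ large, $\ord_yg<q$, so $g\notin\m_y^{[q]}$. Put $n=q(m-1)+1-l\lceil uq/l\rceil$. Then $n/q$ tends to $m-1-u>3/\eps$. As in the previous proof, $H^0(nK)$ surjects onto $\sO/\m_y^{[q]}$ for $q$ large. By \eqref{eq:T1} there is $h\in H^0(nK)$ such that $\sigma=T(gh)$ does not vanish at $y$. The bound at $x$ is \eqref{eq:T2}.
\end{proof}

\section{Two results on fibrations}\label{sec:two}

In this section we prove Theorems~\ref{thm:fibration} and~\ref{thm:fiber}, on which Theorem~\ref{Volume} rests. Both concern the following notion.

\begin{definition}\label{def:fiber}
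Let $\delta>0$. A \emph{fiber of depth $\delta$} consists of the following data.
\begin{itemize}
\item[(i)] A resolution $\tX$ and a surjective morphism $f:\tX\to Y$ onto a smooth projective variety of dimension $3-d$, where $d\in\{1,2\}$. These are defined over $k_0$, and $k_0(Y)$ is algebraically closed in $k_0(X)$.
\item[(ii)] A generic closed point $y\in\tX$. We put $b=f(y)$, and denote by $W$ the reduced fiber over $b$.
\item[(iii)] Sections $s_1,\dots,s_n\in H^0(\tX,lP)$, with $N\mid l$, such that $\ord_Ws_i\ge\delta l$ for all $i$, and $W$ is the only irreducible component of their common zero locus which passes through $y$.
\end{itemize}
\end{definition}

The fiber over $b$ is a geometric generic fiber of $f$. So $W$ is irreducible of dimension $d$, and $y$ is generic on $W$ over the algebraic closure of $k_0(b)$. As $y\in W$, no divisor defined over $k_0$ contains $W$.

\begin{theorem}\label{thm:fibration}
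Assume that $\eps\le1$ and $6\cdot10^6\,\eps<(K_X^3)^{1/3}$. Then there is a fiber of depth $8\eps$.
\end{theorem}

The search for a gap in a sequence of base loci is due to Ein, K\"uchle and Lazarsfeld \cite{EKL95}. In characteristic $0$, Hwang and Keum \cite{HK03} showed that a small Seshadri constant leads to a fibration. For Seshadri constants of Cartier divisors on threefolds in characteristic $p$, see also \cite{Sa24}.

\begin{proof}
For a generic closed point $x$ and $t>0$, let $S_t(x)$ be the set of all $s\in H^0(\tX,lK)$, $l\ge1$, with $\ord_xs>tl$. Let $B_t(x)$ be their common zero locus. It contains $x$, increases with $t$, and is stable under $\operatorname{Aut}(k/k_0(x))$.

\begin{lemma}\label{lem:triangle}
Let $t\ge\eps$ and $t'=72t^2/\eps$. Let $x,y$ be generic closed points with $y\in B_t(x)$. Then $S_{t'}(x)\subset S_{4t}(y)$. In particular $B_t(y)\subset B_{t'}(x)$.
\end{lemma}

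\begin{proof}
Suppose that $s\in S_{t'}(x)$ has degree $l$ and $\ord_ys\le4tl$. Apply Proposition~\ref{prop:root} with $u=1/(8t)$. As $\eps\le1$, we have $m\le6/\eps$. The section $\sigma$ satisfies
$$\ord_x\sigma>ut'-3=9t/\eps-3\ge6t/\eps\ge tm .$$
So $\sigma\in S_t(x)$ and $\sigma(y)\ne0$, which contradicts $y\in B_t(x)$.
\end{proof}

Put $t_0=2\eps$ and $t_{i+1}=72t_i^2/\eps$. Then $t_1=288\eps$ and $t_2<6\cdot10^6\eps$. Let $d_i$ be the dimension of $B_{t_i}(x)$ at $x$. It is the same for all generic closed points $x$.

There is a curve $C$ with $P\cdot C<t_0\mult_xC$. If $s\in S_{t_0}(x)$, then $s^N$ vanishes on $C$, by \eqref{eq:divisible}. So $d_0\ge1$. On the other hand $t_2^3<P^3$, so asymptotic Riemann--Roch gives a non-zero element of $S_{t_2}(x)$. So $d_2\le2$. Hence $d_i=d_{i+1}$ for $i=0$ or $i=1$. Call this number $d$, and put $t=t_i$, $t'=t_{i+1}$.

Let $W$ be a $d$-dimensional component of $B_t(x)$ through $x$. It is also a component of $B_{t'}(x)$, and is defined over the algebraic closure $k_1$ of $k_0(x)$. Choose $y\in W$ generic over $k_1$. A closed set defined over $k_0$ which contains $y$ contains $W$, hence $x$. So $y$ is a generic closed point of $\tX$. It lies on no component of $B_{t'}(x)$ other than $W$. By Lemma~\ref{lem:triangle}, $B_t(y)\subset B_{t'}(x)$, and $B_t(y)$ has dimension $d$ at $y$. Therefore $W$ is the only component of $B_t(y)$ through $y$.

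It follows that $W$ is stable under $\operatorname{Aut}(k/k_0(y))$. So the smallest field of definition $k_W\supset k_0$ of $W$ lies in the perfect closure of $k_0(y)$. Let $E$ be the subfield of $k_0(y)\simeq k_0(X)$ consisting of the elements algebraic over $k_W$. Then $E$ is algebraically closed in $k_0(y)$, and $\overline E=\overline{k_W}\subset k_1$. So $y$ is generic on $W$ over $\overline E$, and $k_0(y)$ has transcendence degree $d$ over $E$.

Let $Y$ be a smooth projective model of $E$. Replace $\tX$ by a resolution, defined over $k_0$, of the graph of $\tX\dashrightarrow Y$, and $W$ by its strict transform. Nothing changes near $y$. The reduced fiber through $y$ is the closure of $y$ over $\overline E$, that is, $W$.

Finally, choose finitely many elements of $S_{t'}(x)$, defined over $k_1$, which cut out $B_{t'}(x)$. Raise them to powers of a common degree $l$ divisible by $N$, and divide by $\zeta^{l/N}$. The resulting sections satisfy $\ord_Ws_i=\ord_ys_i>4tl\ge8\eps l$, by Lemma~\ref{lem:triangle}. This proves Theorem~\ref{thm:fibration}.
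\end{proof}

\begin{theorem}\label{thm:fiber}
For a fiber of depth $\delta$, one has
$$\eps(P|_W,y)\ge\frac{\delta}{4\delta+4}.$$
\end{theorem}

\begin{proof}
Let $J=\m_b\sO_{\tX}$, and let $V$ be the scheme-theoretic fiber, defined by $J$. Local coordinates $a_1,\dots,a_{3-d}$ at $b$ generate $J$ near $V$, and form a regular sequence at every point of $V$. So the subschemes defined by $J^i$ and by $J^{[q]}$ have no embedded points. Let $(R,\m)$ be the local ring of $\tX$ along $W$. The $s_i$ generate an $\m$-primary ideal of $R$.

The first lemma is the subadjunction inequality. It uses Fedder's description of $(J^{[q]}:J)$ \cite{Fe83}, in the spirit of $F$-adjunction \cite{Sc09}. Letting the cutting section depend on $q$ is an idea of \cite{CTX15}.

\begin{lemma}\label{lem:subadjunction}
Let $\lambda>0$. Assume that, for every $q$, each product of at least $\lambda q/l$ of the $s_i$, with repetitions allowed, lies in $J^{[q]}R$. Then
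$$K\cdot P^{d-1}\cdot W\le(1+\lambda)\,P^d\cdot W .$$
\end{lemma}

\begin{proof}
Below, $O(1)$ denotes a quantity bounded independently of $q$.

By \eqref{eq:kodaira}, there are finitely many sections $g_i$ of $J(l_1P)$, for some $l_1$ divisible by $N$, which generate $JR$. Take a product of the $s_i$ not in $J^{[q]}R$, with as many factors as possible. Multiply it by as many of the $g_i$ as possible without entering $J^{[q]}R$. A fixed power of $JR$ lies in $(s_1,\dots,s_n)R$, so the second step uses $O(1)$ factors. We obtain
$$\Phi\in H^0(\tX,l_qP),\qquad l_q\le\lambda q+O(1),$$
with $\Phi\notin J^{[q]}R$ and $J\Phi\subset J^{[q]}R$. As there are no embedded points, $J\Phi\subset J^{[q]}$ all along $V$. Multiplication by $(\prod a_i)^{q-1}$ identifies $\sO_V$ with $(J^{[q]}:J)/J^{[q]}$. Hence
\begin{equation}\label{eq:c}
\Phi\equiv\Big(\prod a_i\Big)^{q-1}c\pmod{J^{[q]}},\qquad 0\ne c\in H^0(V,l_qP).
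\end{equation}
We shall show that $c$ vanishes to high order along $\Delta$.

We choose a finite set of points $z\in V$ with $\eps(P|_V,z)>0$. If $d=1$, then $P|_V$ is ample, and we take all points of $W\cap\operatorname{Supp}\Delta$. If $d=2$, we take one point on each component $C$ of $W\cap\operatorname{Supp}\Delta$ with $P\cdot C>0$, lying on no component of $W\cap G$ other than $C$. Then \eqref{eq:kodaira} gives the positivity.

Let $\rho>0$ be a lower bound for these Seshadri constants. Choose $a$ such that Lemma~\ref{lem:jets} applies to $V$, $\rho$ and each $\Sigma=\{z\}$. Fix a multiple $m$ of $N$ with $(m-1-\lambda)\rho>3$. Take $(j,\gamma)$ as in \eqref{eq:gamma} with
$$q(m-1)+1=j+\nu,\qquad N\mid\nu .$$
For $h\in H^0((\nu-l_q)P+aH)$, the product $\gamma\zeta^{\nu/N}\Phi h$ is a section of $(q(m-1)+1)K$. Its trace is a section of $mK$, so it is divisible by $\zeta^{m/N}$, by \eqref{eq:divisible}.

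Work in $\sO_{\tX,z}$, and put $I=J+(\zeta^{m/N})$. The germs $h$ such that $T(\gamma\zeta^{\nu/N}\Phi h)\in I$ form a module over the subring of $q$-th powers. This module contains $J$, since $J\Phi\subset J^{[q]}$. It contains the global sections above, which surject onto $\sO_{V,z}/\m_z^{3q}$ for $q$ large. By Nakayama's lemma it is the whole local ring. So \eqref{eq:T1} gives
$$\gamma\zeta^{\nu/N}\Phi\in J^{[q]}+(\zeta^{qm/N}).$$
The $a_i$ together with $\zeta$ form a regular sequence at $z$. Using \eqref{eq:c}, we may therefore cancel first $(\prod a_i)^{q-1}$ and then $\zeta^{\nu/N}$. We get
\begin{equation}\label{eq:div}
\gamma c\in\zeta^{\kappa}\sO_{V,z},\qquad N\kappa=qm-\nu=q+j-1\ge q .
\end{equation}
Note that $\gamma c\ne0$, as $\gamma$ is not a zero divisor on $V$.

Let $d=2$. The geometric generic fiber of a fibration over a curve is reduced (\cite[Lem.~7.2]{Ba01}), so $V=W$. Intersect the divisor of $\gamma c$ with the nef class $P$. By \eqref{eq:div},
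$$q\,\Delta\cdot P\cdot W\le l_q\,P^2\cdot W+O(1).$$

Let $d=1$. By \eqref{eq:div}, the line bundle $\mathcal M=\sO_V(l_qP+jK-aH-\kappa N\Delta)$ has a non-zero section. As $V$ has no embedded points, $\sO_V$ has a finite filtration whose quotients are torsion-free $\sO_W$-modules. The section gives a non-zero map from $\mathcal M^{-1}|_W$ to one of these quotients. So $\deg\mathcal M|_W$ is bounded below independently of $q$, and
$$q\,\Delta\cdot W\le l_q\,P\cdot W+O(1).$$

In both cases we divide by $q$, let $q$ tend to infinity, and use $K=P+\Delta$.
\end{proof}

For $d=1$ the fiber $V$ can be non-reduced, and we have no bound on its multiplicity. The next lemma shows that this does not matter. Its proof exploits a non-constant function on $W$, in the manner of the movable divisor found by Ji and Waldron \cite{JW21} on geometrically non-reduced varieties.

\begin{lemma}\label{lem:thick}
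Assume that $d=1$ and $P\cdot W\le\delta/2$. Then the hypothesis of Lemma~\ref{lem:subadjunction} holds with $\lambda=4/\delta$.
\end{lemma}

\begin{proof}
Put $E=k_0(Y)$ and $F=k_0(X)$. Then $F\subset R$, and $F$ embeds in the residue field $k(W)$. Let $t_1,t_2$ be a separating transcendence basis of $E/k_0$. Put $\tau_i=t_i(b)$ and $a_i=t_i-\tau_i$. Note that $J^{2q}\subset J^{[q]}$. If $dt_1\wedge dt_2\ne0$ in $\Omega^2_F$, then $JR=\m$ and the lemma is clear.

Assume that $dt_1\wedge dt_2=0$. As $E$ is algebraically closed in $F$, we have $E\cap F^p=E^p$. So $t_1\notin F^p$, and $dt_2=\theta\,dt_1$ with $\theta\in F$.

We claim that $\theta\notin E$. Otherwise, a derivation $\partial$ of $F$ with $\partial t_1=1$ preserves $E$. Every derivation $\partial'$ of $F$ agrees on $E$ with $(\partial't_1)\,\partial$. Taking $\partial'=\partial^p$, we get $\partial^p|_E=0$. So the kernel of $\partial|_E$ has index $p$ in $E$, whereas $E^p$ has index $p^2$. But this kernel is killed by all derivations of $F$, so it lies in $E\cap F^p=E^p$, a contradiction. Thus $\theta$ is transcendental over $E$, and $\theta|_W$ is not constant.

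Since $dt_1\wedge dt_2=0$, we have $t_2\in F^p(t_1)$. Whenever $t_2\in F^e(t_1)$ for a power $e\ge p$ of $p$, we can write
$$t_2=\sum_{i<e}c_i^e\,t_1^i\quad(c_i\in F),\qquad w:=\sum_{i<e}c_i\,\tau_1^{i/e}-\tau_2^{1/e}\in R .$$
Then $\theta=\sum_i i\,c_i^e\,t_1^{i-1}$, and
\begin{equation}\label{eq:a2}
a_2=w^e+\theta'a_1,\qquad\theta'\in R,\quad \theta'\equiv\theta\pmod\m .
\end{equation}
So $JR=(a_1,w^e)$, and $e$ is at most the length of $R/JR$. We take $e$ maximal. The function $\theta|_W$ is a non-constant $e$-th power, hence
\begin{equation}\label{eq:degtheta}
\deg(\theta|_W)\ge e .
\end{equation}

Next we show that $\m=(a_1,w)$. If not, $\sum_i\tau_1^{i/e}\,dc_i\wedge dt_1$ vanishes in $\Omega^2_F\otimes_Fk(W)$. In $k(W)$ we have $\tau_1=t_1$, and the $t_1^{i/e}$, $0\le i<e$, are linearly independent over $F$. So all $dc_i\wedge dt_1$ vanish, that is, $c_i\in F^p(t_1)$. Then $t_2\in F^{ep}(t_1)$, against the choice of $e$.

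Let $v$ be the monomial valuation of $R$ with $v(a_1)=e$ and $v(w)=1$. Then $J^iR=\{v\ge ei\}$. Let $s$ be a non-zero section among the $s_i$, and put $r=v(s)$. Every monomial $a_1^\alpha w^\beta$ of the $v$-initial form of $s$ satisfies $e\alpha+\beta=r$ and $\alpha+\beta\ge\delta l$. So the least exponent $\beta_0$ of $w$ which occurs satisfies
$$\beta_0\ge\delta l-r/e .$$

The section $s^e$ lies in $J^rR$, hence in $J^r$ all along $V$. Its image in $(J^r/J^{r+1})\otimes\sO_W(elP)$ is a binary form $Q(a_1,a_2)$ of degree $r$ with coefficients in $H^0(W,elP)$. By \eqref{eq:a2}, $Q(a_1,w^e+\theta a_1)$ is the $v$-initial form of $s^e$. So $Q\ne0$, and $(a_2-\theta a_1)^{\beta_0}$ divides $Q$ over $k(W)$.

Define the height of a non-zero form over $k(W)$ to be the degree of the map from the normalization of $W$ to projective space given by its coefficients. It is non-negative, and additive in products by Gauss' lemma. Hence $\beta_0\deg(\theta|_W)\le el\,P\cdot W$. By \eqref{eq:degtheta}, $\beta_0\le l\,P\cdot W\le\delta l/2$, so $v(s)\ge e\delta l/2$. A product of at least $4q/(\delta l)$ of the $s_i$ therefore lies in $J^{2q}R\subset J^{[q]}R$.
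\end{proof}

We return to the theorem. Let $d=1$, so that $\eps(P|_W,y)=P\cdot W$. We may assume that $P\cdot W\le\delta/2$. The integer $K\cdot W$ is at least $P\cdot W>0$. The two lemmas give $1\le(1+4/\delta)\,P\cdot W$, which is enough.

Let $d=2$. Then $JR=\m$, so Lemma~\ref{lem:subadjunction} applies with $\lambda=1/\delta$. The generic fiber of $f$ is a regular projective surface over $k_0(Y)$ with big canonical class. Contracting exceptional curves of the first kind, we obtain a regular projective surface $S$ with $K_S$ nef and big (see \cite{Tan18}). Let $M$ be the pull-back of $K_S$ to $W$. It is a nef and big Cartier divisor, and $K|_W-M$ is effective. So on $W$,
$$M\cdot P\le(1+1/\delta)\,P^2 .$$
For rational $\rho>2(1+1/\delta)$, the class $\rho P-M$ has positive square and positive intersection with $P$, so it is big. As $y$ is generic on $W$, every curve $C\subset W$ through $y$ therefore satisfies
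$$2(1+1/\delta)\,P\cdot C\ge M\cdot C .$$
It remains to prove the next lemma. The argument is that of \cite{BS11} and \cite{Mu24}.

\begin{lemma}
For every integral curve $C\subset W$ through $y$, one has $\mult_yC\le2\,M\cdot C$.
\end{lemma}

\begin{proof}
The surface $S_k$ is integral and Gorenstein. Let $S'$ be the minimal resolution of its normalization. The pull-back of $K_S$ to $S'$, again denoted by $M$, is $K_{S'}+D$ with $D$ effective. As $y$ is generic, $W$ and $S'$ are isomorphic near $y$, the point $y$ is not on $D$, and $i:=M\cdot C$ is a positive integer. On $S'$ we have $K_{S'}\cdot C\le i$. We also have $C^2\le i^2$ by the Hodge index theorem, as $M^2\ge1$. So $\mu=\mult_yC$ satisfies
$$\mu(\mu-1)\le2p_a(C)\le i^2+i+2 .$$
Hence $\mu\le i+1\le2i$.
\end{proof}

This proves Theorem~\ref{thm:fiber}.
\end{proof}

\section{Proof of Theorems \ref{Volume}, \ref{Lower} and \ref{Main}}\label{sec:main}

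\begin{proof}[Proof of Theorem~\ref{Volume}]
By Lemma~\ref{lem:birational}, it suffices to show that
$$\eps\ge\min\Big\{\frac18,\ \frac{(K_X^3)^{1/3}}{6\cdot10^6}\Big\}.$$
Suppose not. Then Theorem~\ref{thm:fibration} gives a fiber of depth $8\eps$. Let $C$ be a curve through $y$. If $C\not\subset W$, some $s_i$ does not vanish on $C$, and $\ord_ys_i\ge8\eps l$. So $P\cdot C\ge8\eps\mult_yC$. Since $\eps(P,y)=\eps$, it follows that $\eps(P|_W,y)=\eps$. Theorem~\ref{thm:fiber} now gives $\eps\ge8\eps/(32\eps+4)$, that is, $\eps\ge1/8$. This is a contradiction.
\end{proof}

For Theorem~\ref{Lower} we follow Tsuji's observation, used in \cite{HM06} and \cite{Ta06}, that varieties of small volume are birationally bounded. In characteristic $0$ one concludes by the deformation invariance of plurigenera, which fails in characteristic $p$. We replace it by the two lemmas below, and by a comparison of fixed parts as in Nakayama's study of divisors of numerical dimension zero \cite{Na04}. The first lemma is a variant of Keeler's argument \cite{Ke08}.

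Let $X$ be a minimal threefold of general type in characteristic $p$. Let $Z$ be a smooth projective threefold birational to $X$, and $\alpha:\tX\to Z$, $\pi:\tX\to X$ a common resolution.

\begin{lemma}\label{lem:fixed}
Let $A$ be very ample on $Z$, and $m\ge1$. Then $|mK_Z+4A|$ is not empty, and all its fixed components are contracted by $Z\dashrightarrow X$.
\end{lemma}

\begin{proof}
The open set where $Z\dashrightarrow X$ is an isomorphism meets every prime divisor which is not contracted. So it suffices to show that a closed point $z$ of this set is not a base point.

By Fujita vanishing and Castelnuovo--Mumford regularity, there is an ample divisor $A_X$ such that $lK_X+A_X$ is globally generated for all $l\ge0$ divisible by $N$. Put $A'=\alpha_*\pi^*A_X$. As $\alpha_*\Delta$ is effective and misses $z$, each $lK_Z+A'$ has a section not vanishing at $z$. For $q$ large, the divisors $jK_Z+qA-A'$, $0\le j<N$, are globally generated. So $(q(m-1)+1)K_Z+qA$ has a section not vanishing at $z$. Multiplying it by the sections of $3qA$, we see that $H^0(K_Z+q((m-1)K_Z+4A))$ surjects onto $\sO/\m_z^{[q]}$. Now apply $T$.
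\end{proof}

\begin{lemma}\label{lem:contracted}
$K_Z$ is not numerically equivalent to a $\Q$-divisor all of whose components are contracted by $Z\dashrightarrow X$.
\end{lemma}

\begin{proof}
The divisor $\alpha^*K_Z-\pi^*K_X$ is anti-nef over $Z$, and its image on $Z$ is $\alpha_*\Delta\ge0$. It is effective by the negativity lemma. So $\Delta\ge K_{\tX}-\alpha^*K_Z$, and every $\alpha$-exceptional divisor is $\pi$-exceptional. Hence, if all components of $D$ are contracted, $\alpha^*D$ is $\pi$-exceptional. For $A_X$ ample we get $\alpha^*D\cdot(\pi^*A_X)^2=0$, whereas $\alpha^*K_Z\cdot(\pi^*A_X)^2\ge K_X\cdot A_X^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Lower}]
Suppose that there are minimal threefolds of general type $X_i$, over algebraically closed fields $k_i$ of positive characteristic, with $v_i=K_{X_i}^3\to0$. Put $m_i=\lceil50+4\cdot10^7v_i^{-1/3}\rceil$. Then $m_i\to\infty$, and $m_i^3v_i\le c$ for a constant $c$.

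By Theorem~\ref{Volume}, $|m_iK_{X_i}|$ maps $X_i$ birationally onto a variety of degree at most $c$. After a general projection, a subsystem maps $X_i$ birationally onto a hypersurface in $\P^4$ of degree at most $c$. We may assume that this degree is constant. Let $\xi_i$ be the corresponding points of the space of hypersurfaces over $\Z$. Let $B$ be a minimal closed subset containing $\xi_i$ for infinitely many $i$, and discard the other indices. Then $B$ is irreducible, and each non-empty open subset of $B$ contains almost all $\xi_i$.

The geometric generic hypersurface over $B$ is integral. Let $Z$ be a projective resolution of it; it may have characteristic $0$. We spread $Z$ out to a smooth projective family over an integral scheme $B'$ of finite type over $\Z$ dominating $B$, whose geometric fibers are resolutions of the corresponding hypersurfaces. Let $L$ be the pull-back of the hyperplane class and $A$ a relatively very ample divisor. After shrinking $B'$, there is an integer $a>0$ such that $aL-5A$ is effective on every fiber.

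Below we replace $B'$ by other integral schemes of finite type dominating it. For each such choice, almost all $\xi_i$ lift to $B'(k_i)$, and we write $Z_i$ for the fiber over a lift. It is birational to $X_i$, and $m_iK_{Z_i}-L$ is effective.

Fix $m\ge1$. Shrink $B'$ so that the direct image of $\sO(mK+4A)$, with $K$ now the relative canonical class, is locally free and commutes with base change. By Lemma~\ref{lem:fixed} for the $Z_i$, the system $|mK_Z+4A|$ is not empty. Write it as $|M_m|+F_m$, with $F_m$ the fixed part. For $i$ large, the semicontinuity of $h^0$ gives
$$\vol(mK_Z+5A)\le\vol(mK_{Z_i}+5A)\le(m+am_i)^3v_i\le(1+a)^3c .$$
Let $M'$ be the free part of $|M_m|$ on the blow-up of its base ideal. Then
$$\vol(mK_Z+5A)\ge(M'+A)^3\ge3\,M'\cdot A^2=3\,M_m\cdot A^2 .$$
So the degree of the effective divisor $M_m$ is bounded independently of $m$, and the $M_m$ lie in finitely many numerical classes. Choose $m<m'$ with $M_m\equiv M_{m'}$. Then
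\begin{equation}\label{eq:relation}
(m'-m)K_Z\equiv F_{m'}-F_m .
\end{equation}

Replace $B'$ so that base change holds for both $m$ and $m'$, and $F_m$, $F_{m'}$ extend to relative effective divisors along which all sections of the corresponding line bundles vanish. Their restrictions to $Z_i$ lie in the fixed parts of $|mK_{Z_i}+4A|$ and $|m'K_{Z_i}+4A|$. By Lemma~\ref{lem:fixed}, they are contracted by $Z_i\dashrightarrow X_i$. Numerical equivalence of divisors specializes in smooth projective families, so \eqref{eq:relation} holds on $Z_i$. This contradicts Lemma~\ref{lem:contracted}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
By Theorems~\ref{Volume} and~\ref{Lower}, we may take $m_0=\lceil50+4\cdot10^7\,v_0^{-1/3}\rceil$.
\end{proof}

\end{document}
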